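\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thmm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand\bE{{\mathbb E}}
\newcommand\bR{{\mathbb R}}
\newcommand\ve{\varepsilon}
\newcommand\fe{{\mathfrak e}}
\newcommand\cB{{\mathcal B}}
\newcommand\cR{{\mathcal R}}
\newcommand\cN{{\mathcal N}}
\newcommand\cX{{\mathcal X}}
\newcommand\cY{{\mathcal Y}}
\newcommand\bS{{\mathbf S}}
\newcommand\bU{{\mathbf U}}
\newcommand\bT{{\mathbf T}}
\newcommand\sfa{{\mathsf a}}
\newcommand\sfb{{\mathsf b}}
\newcommand\sfd{{\mathsf d}}
\newcommand\sfJ{{\mathsf J}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Diffusive energy transport in a Hamiltonian chain at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

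\begin{abstract}
We consider a chain of geodesic flows on a hyperbolic surface, with energies in a bounded window, perturbed by a small on-site potential and a small nearest neighbor interaction. The dynamics is Hamiltonian and analytic, and the coupling is kept fixed. We show that energy transport is at most diffusive, uniformly in time and volume. In particular the Green--Kubo integral is bounded. For an explicit subclass we show that it is also bounded away from zero, and that macroscopic energy profiles in a chain of length $N$ relax on the time scale $N^2$.
\end{abstract}
\maketitle

\section{Introduction}
Heat spreads diffusively in an insulating solid. To deduce this from Hamilton's equations is a basic open problem of non-equilibrium statistical mechanics, see \cite{BLR}. The first quantity to control is the Green--Kubo conductivity, that is the variance of the time integrated energy current per unit time and volume. In a normal conductor it stays away from zero and infinity when first the volume and then the time diverge. Its convergence for purely Hamiltonian lattices is discussed as an open problem in \cite{BHLLO,Li}. We know of no published proof even of two-sided bounds for a smooth Hamiltonian chain.

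Progress has come from changing the problem in one of three ways. One can add noise \cite{Va,LO,LOS,BHLLO}. One can give up the Hamiltonian structure, as for coupled maps \cite{BK} or thermostatted chains \cite{Ru2}. Or one can let a small parameter tend to zero. Gaspard and Gilbert \cite{GG} proposed the weak coupling limit as a first step, and Dolgopyat and Liverani \cite{DL} carried it out for a fixed number of geodesic flows, on the time scale $\ve^{-2}$. Canestrari, Liverani and Olla \cite{CLO} derived the heat equation for a harmonic chain driven by an external chaotic field, with a small parameter $\ve\le N^{-\alpha}$, $\alpha>6$.

Here we study a variant of the model of \cite{DL} and keep the coupling \emph{fixed}. We prove diffusive upper bounds that hold for all times and all lengths of the chain. For a subclass of interactions we prove matching lower bounds, in and out of equilibrium. We do not prove that the Green--Kubo integral converges, and we do not derive the heat equation.

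At fixed coupling the chain is a partially hyperbolic flow with $2N-1$ central directions on each energy surface. For such systems ergodicity is usually obtained from accessibility \cite{BW}, with no estimates. The recent quantitative results \cite{TZ,CF} concern systems of fixed dimension. We do not estimate a rate of mixing. We show instead that the current is \emph{exactly} the divergence of a stable vector field plus the divergence of an unstable one, with bounds independent of $N$.

Three ingredients have known antecedents. Splitting a vector field into stable and unstable parts and integrating by parts is familiar from linear response \cite{Ru1}. The decomposition plays the role of the $H_{-1}$ bound on the current in stochastic models \cite{KV,Va}. To generate the central directions we use the slope of the stable bundle along unstable leaves, modulo affine functions. This is Tsujii's \emph{template} \cite{Ts}.

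Section \ref{sec:model} describes the model, states the results and deduces them from the later sections. Section \ref{sec:heu} explains the argument informally. Sections \ref{sec:lin} and \ref{sec:su} study the linearized flow. Section \ref{sec:moves} constructs the templates and section \ref{sec:dec} proves the decomposition. Section \ref{sec:var} turns it into estimates on the transport. The appendix checks that the templates do not vanish.

\section{The model and the results}\label{sec:model}
Let $M$ be a compact connected oriented surface of curvature $-1$. Let $W:M\to\bR$ and $V:M^2\to\bR$ be real analytic. We assume throughout:
\begin{itemize}
\item[(ND)] $W$ is not constant, and for each $q\in M$ and each nonzero $w\in T_qM$ the function $q'\mapsto d_qV(q,q')w$ is not constant.
\end{itemize}
For example, take $V(q,q')=-\langle\iota(q),\iota(q')\rangle$, where $\iota$ is an analytic immersion of $M$ in a Euclidean space with $\int_M\iota=0$.

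A single particle has Hamiltonian and phase space
\[
\fe(q,p)=\big(|p|^2+2\ve W(q)\big)^{1/2},\qquad \cN=\{1\le\fe\le2\}\subset T^*M .
\]
It follows the Newtonian trajectories of the potential $\ve W$, with speed close to one. We use $\fe$ and the direction $\xi\in T^1M$ of $p$ as coordinates. Then $\cN=[1,2]\times T^1M$ and the Liouville measure is $\fe\,d\fe\,d\xi$.

Let $\phi(\fe)=(\fe-1)(2-\fe)$. The interaction is specified by maps $\Theta_\delta(\cdot\,;z'):\cN\to\cN$, analytic in $(\delta,z,z')$, with $\Theta_0=\mathrm{id}$ and
\[
\fe(\Theta_\delta(z;z'))=\fe+\delta\,\phi(\fe)\phi(\fe')\,\mathcal V_\delta(z,z'),\qquad \mathcal V_0=V(q,q'),
\]
where $\mathcal V$ is analytic. On $P=\cN^\Lambda$, $\Lambda=\{1,\dots,N\}$, with the standard symplectic form, we consider the nearest neighbor Hamiltonian
\[
H=\sum_{x\in\Lambda}h_x,\qquad h_x=\fe(\Theta_\delta(z_x;z_{x+1}))\ \ (x<N),\qquad h_N=\fe(z_N).
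\]
The factors $\phi$ make $P$ invariant under the flow $\Phi_t$ of $H$. We call the chain \emph{balanced} if each $\Theta_\delta(\cdot\,;z')$ preserves the Liouville measure. There are two basic examples.

\emph{Potential coupling.} The map $\Theta_\delta=(\fe+\delta\phi(\fe)\phi(\fe')V,\xi)$ gives
\begin{equation}\label{eq:pot}
H=\sum_x\fe_x+\delta\sum_x\phi(\fe_x)\phi(\fe_{x+1})V(q_x,q_{x+1}).
\end{equation}

\emph{Balanced coupling.} Suppose $\int V(q,q')dq=0$. Let $\Theta_\delta$ be the time $\delta\phi(\fe')$ map of the divergence free vector field
\[
\phi(\fe)V(q,q')\,\partial_\fe-\fe^{-1}(\fe\phi(\fe))'\,\nabla_q\Delta_q^{-1}V(q,q'),
\]
with the gradient lifted horizontally to $T^1M$. This chain is balanced, and it differs from \eqref{eq:pot} by nearest neighbor terms of order $\delta^2$.

Let $\bE_\beta$, $\beta\in\bR$, be the expectation for the Gibbs measure $\mu_\beta$, whose Liouville density is proportional to $e^{-\beta H}$. We have $\dot h_x=J_{x-1}-J_x$, with currents $J_x=\{h_{x+1},h_x\}$ and $J_0=J_N=0$. For $\lambda\in\bR^\Lambda$ put
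\[
\Psi_\lambda(t)=\sum_x\lambda_x\,h_x\circ\Phi_t .
\]
Let $\nabla\lambda_x=\lambda_{x+1}-\lambda_x$, with $\nabla\lambda_0=\nabla\lambda_N=0$, and $\Delta\lambda_x=\nabla\lambda_x-\nabla\lambda_{x-1}$. The norm $\|\cdot\|_2$ of a sequence is the Euclidean one.

\begin{thmm}\label{thm:eq}
For each sufficiently small $\vartheta>0$ there is $\ve_0>0$ such that the following holds when $0<\ve\le\ve_0$ and $\delta=\vartheta\ve$.
\begin{enumerate}
\item[(a)] There is $K$ such that, for all $N$, $\beta$, $\lambda$ and $t\ge0$,
\[
\bE_\beta\,e^{\Psi_\lambda(t)-\Psi_\lambda(0)}\le e^{Kt\|\nabla\lambda\|_2^2}.
\]
In particular $\bE_\beta(\Psi_\lambda(t)-\Psi_\lambda(0))^2\le2Kt\|\nabla\lambda\|_2^2$.
\item[(b)] If the chain is balanced, then for each $\beta$ there are $c_*,t_0>0$ such that, for all $N$ and all non constant $\lambda$,
\[
\bE_\beta(\Psi_\lambda(t)-\Psi_\lambda(0))^2\ge c_*t\|\nabla\lambda\|_2^2\qquad\text{when }t_0\le t\le c_*\frac{\|\nabla\lambda\|_2^2}{\|\Delta\lambda\|_2^2}.
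\]
\end{enumerate}
\end{thmm}

For the Fourier mode of wave number $k$, the range in (b) extends to times of order $k^{-2}$, as for the heat equation. The choice $\lambda_x=x$ gives the Green--Kubo integral.

\begin{cor}
Let
\[
D_N(t)=\int_0^t\Big(1-\frac st\Big)\frac1N\sum_{x,y}\bE_\beta(J_x\circ\Phi_s\cdot J_y)\,ds .
\]
Then $\sup_{N,t}D_N(t)<\infty$. If the chain is balanced, then $\inf_{t\ge t_0}\liminf_{N\to\infty}D_N(t)>0$.
\end{cor}

Out of equilibrium, consider the energy profile in the diffusive scale,
\[
\pi^N_t(\varphi)=\frac1N\sum_x\varphi(x/N)\,h_x\circ\Phi_{N^2t},\qquad\varphi\in C^1([0,1]).
\]

\begin{thmm}\label{thm:neq}
Take $\ve,\delta$ as in Theorem \ref{thm:eq}. Let the initial conditions have any law whose relative entropy with respect to $\mu_0$ is at most $C_0N$.
\begin{enumerate}
\item[(a)] $\limsup_N\bE|\pi^N_t(\varphi)-\pi^N_0(\varphi)|\le2\|\varphi'\|_\infty\sqrt{KC_0t}$.
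\item[(b)] If the chain is balanced and $\int\varphi=0$, then
\[
\lim_{t\to\infty}\limsup_{N\to\infty}\bE\Big|\frac1t\int_0^t\pi^N_s(\varphi)\,ds\Big|=0 .
\]
\end{enumerate}
\end{thmm}

So the profile does not move in times $o(N^2)$, and it is flat on average over times much longer than $N^2$. The time average cannot be dropped, since one may start from the image under $\Phi_{-N^2t}$ of a state with a non flat profile.

\begin{rem}
The kinetic energy of degree one and the factors $\phi$ resemble the two modifications made at low energy in \cite[Section 4]{DL}. There they are eventually removed. Here they are part of the model, and they keep the hyperbolicity rates close to one. Our results do not cover the original Hamiltonian of \cite{DL}. The potential $W$ is used to control the phases of the particles. Balance is used only for the lower bounds, through Lemma \ref{lem:grad}. We do not track the dependence of $K$ and $c_*$ on $\ve$.
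\end{rem}

\begin{proof}[{\bf Proof of Theorems \ref{thm:eq} and \ref{thm:neq}}]
We have $\Psi_\lambda(t)-\Psi_\lambda(0)=\int_0^t\sum_x\nabla\lambda_x\,J_x\circ\Phi_s\,ds$. By Lemma \ref{lem:coord} each $J_x$ is a divergence, so Theorem \ref{thm:eq}(a) is a case of Corollary \ref{cor:conc}. Theorem \ref{thm:eq}(b) is Lemma \ref{lem:lower}.

Suppose $\bE_0e^{sQ}\le e^{bs^2}$ for all real $s$. Then the entropy inequality gives
\begin{equation}\label{eq:ent}
\bE|Q|\le2\sqrt{b(C_0N+\ln2)}.
\end{equation}
For $Q=\pi^N_t(\varphi)-\pi^N_0(\varphi)$ we can take $b=Kt\|\varphi'\|^2_\infty/N$. This proves Theorem \ref{thm:neq}(a).

For (b), let $F\in C_c^\infty((1,2))$ satisfy $0\le F\le2$ and $F(h)=h$ outside a set of single site probability $p$. In a balanced chain the $h_x$ are i.i.d.\ under $\mu_0$, see section \ref{sec:lin}. The relative entropy is constant in time. By the entropy inequality, the expected fraction of sites with $F(h_x)\ne h_x$ is at most $(C_0+1)/\ln p^{-1}$ at all times. So it suffices to prove (b) with $F(h_x)$ in place of $h_x$. We may also subtract from $\varphi(x/N)$ its average, which is $o(1)$.

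Summation by parts now gives $\sum_x\varphi(x/N)F(h_x)=\sum_x\lambda_x(F(h_{x+1})-F(h_x))$, with $\|\lambda\|_2^2\le4N^3\|\varphi\|_\infty^2$. By Lemma \ref{lem:grad} and Corollary \ref{cor:conc}, \eqref{eq:ent} applies to the time average with $b=K_{F,\varphi}/(tN)$. Let $N\to\infty$, then $t\to\infty$, then $p\to0$.
\end{proof}

\section{Heuristic}\label{sec:heu}
Let $A$ be a vector field tangent to the stable bundle and $f=\dv A$. Integration by parts gives $\bE(f\cdot f\circ\Phi_t)=-\bE(A(f\circ\Phi_t))$, which is exponentially small. So $f$ has a finite Green--Kubo integral, and the same holds for unstable fields. The square root of that integral is a seminorm. It is therefore enough to write the current as $\dv A^s+\dv A^u$.

The current is the divergence of a field $Y$ tangent to the energy surfaces. The difficulty is the central part of $Y$. If the invariant bundles were smooth we would use brackets, since $\dv[A,B]=\dv(A\dv B)-\dv(B\dv A)$. But in general the bundles are not even Lipschitz.

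We use finite moves instead. If $g$ moves points along unstable leaves, then $f-g_*f$ is an unstable divergence for any density $f$. So pull-backs of stable fields by such maps are as good as stable fields. The central component of a pull-back is given by a divergent sum over the past. The divergent part is linear in the size of the move, and it cancels in a second difference. These second differences are the templates. They are of order $\ve$ and span all the central directions.

We work with analytic approximations that use a time window of length $\ell$. They produce a stable and an unstable divergence of size $e^{C\eta\ell}$, with $\eta$ small, and an error $\dv Y'$ of size about $e^{-\ell}$. The field $Y'$ is much rougher than $Y$. However, after a shift in time it is rough only in the unstable directions, and averaging over the moves removes that roughness. We can then repeat the construction with a longer window. The windows grow geometrically and the series converges. Every estimate is local, so nothing depends on $N$.

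\section{Coordinates and the linearized flow}\label{sec:lin}
We choose, in this order, $\vartheta$, a small $\eta>0$, $\ve$, and a large integer $n_0$. The constants $C$ and $\kappa\in(0,1]$ may change from line to line but do not depend on $\eta$ or $\ve$. The constants in $\mathcal O(\cdot)$ may depend on $\eta$, and those called $K$ may also depend on $\ve$. No constant depends on $N$, on a site, or on the length of a time window.

Write $T^1M=\Gamma\backslash PSL_2(\bR)$. Let $a(t)=\operatorname{diag}(e^{t/2},e^{-t/2})$, and let $n^+(t)$, $n^-(t)$ be the upper and lower unipotent matrices. Right multiplication by these is generated by vector fields $X,S,U$ with
\[
[X,S]=S,\qquad[X,U]=-U,\qquad[S,U]=2X .
\]
On functions on $M$, both $S$ and $U$ act as the derivative orthogonal to the geodesic. With $r=|p|$, the Hamiltonian vector field of a function $f(r,\xi)$ is
\begin{equation}\label{eq:ham}
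(\partial_rf)X-(Xf)\partial_r+\tfrac1{2r}\big((Uf)S-(Sf)U\big).
\end{equation}

From now on we use the variables $(h_x,\xi_x)=\Theta_\delta(z_x;z_{x+1})$, with $z_N$ unchanged, and we denote a point of $P$ by $z=(h_x,\xi_x)_{x\in\Lambda}$. The change of variables is triangular. So in a balanced chain $\mu_\beta$ is a product measure in the new variables, with factors proportional to $he^{-\beta h}dh\,d\xi$. Let $P_\rho$ be the product of the complex $\rho$-neighborhoods of $\cN$. The radius $\rho$ will be reduced finitely many times.

The fields $S_x$, $X_x$, $U_x$ and
\[
E_x=\phi(h_x)\phi(h_{x+1})(\partial_{h_{x+1}}-\partial_{h_x}),\qquad x<N,
\]
form a frame $(Z_i)$ of $\ker dH$ in the interior of $P$. Their brackets are combinations of the $Z_i$ with local polynomial coefficients. A \emph{vector} always means an element of $\ker dH$, and we identify it with its components $w^i$. We call $S_x$ stable, $U_x$ unstable and $X_x,E_x$ central, and we give them the \emph{rates} $-1$, $1$ and $0$. Each index has a site, and $|i-j|$ is the distance between sites. Divergences are taken with respect to the Liouville measure. For fields with smooth components, $\bE_\beta(Yf)=-\bE_\beta(f\dv Y)$.

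\begin{lem}\label{lem:coord}
The generator of $\Phi_t$ is $\cX=\sum_xX_x+\ve\cY$. The functions $\cY^i$ and $\dv Z_i$ are holomorphic and bounded by $C$ on $P_\rho$, and their derivatives with respect to site $y$ are bounded by $Ce^{-3|i-y|}$. At $\ve=0$ we have $\cY=\cY_0+\vartheta\cY_1$, with finite range fields independent of $\vartheta$. The field $\cY_0$ is a sum of single site fields, and
\begin{equation}\label{eq:first}
[S_x,\cY_0]^{X_x}=-2h_x^{-2}S_xW(q_x),\qquad\cY_1^{E_x}=-X_{x+1}V(q_x,q_{x+1}).
\end{equation}
Finally $J_x=\dv Y_x$, where $Y_x$ has components only at the sites $x,x+1$, and these obey the same bounds as $\cY^i$.
\end{lem}
\begin{proof}
The old variables are recovered from the new ones by contraction, on a fixed complex neighborhood. The dependence of site $x$ on site $y$ is bounded by $(C\delta)^{|x-y|}$.

In the old variables the Liouville measure is a product, and $\cX=\sum\cX^{(x)}$, where $\cX^{(x)}$ is the part acting on site $x$. Each $\cX^{(x)}$ is local, is divergence free and preserves $H$. The field $\cX^{(x+1)}$ changes $h_x$ at the rate $-J_x$, changes $h_{x+1}$ at the rate $J_x$, and fixes the other energies. In particular $J_x=-\dv(h_x\cX^{(x+1)})$.

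Computing the bracket in the variables of site $x+1$ gives
\[
J_x=-\delta\,\phi(\fe_x)\phi(\fe_{x+1})\big(X_{x+1}V+\dots\big),
\]
where the dots are analytic and vanish at $\ve=\delta=0$. Also $\phi(\fe_x)/\phi(h_x)$ is analytic. So the $E_x$ component of $\cX^{(x+1)}$ is analytic, and the bounds follow. By \eqref{eq:ham}, $\cY_0$ is at each site $h^{-2}\big(-WX+\frac12(UW)S-\frac12(SW)U\big)$. This gives \eqref{eq:first}.
\end{proof}

We use the norms
\[
|w|=\sup_i|w^i|,\qquad|w|_x=\sum_ie^{\kappa|i-x|}|w^i|,\qquad\|B\|=\sup_j|BZ_j|_j,
\]
the last for matrices. For a time interval $I$ let $\|w\|_I=\sup_{s\in I}|D\Phi_sw|$. We call $w$ \emph{$I$-bounded} if $\|w\|_I\le1$.

The variational equation is $\dot w=A(\Phi_sz)w$, with $A=A_0+\ve A_1$. Here $A_0$ is the diagonal matrix of the rates and $A_1Z_i=[Z_i,\cY]$. For a continuous path $\omega:[s_0,s_1]\to P_\rho$, not necessarily an orbit, and $k\in\{-1,0,1,2\}$, consider the problem
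\begin{equation}\tag{$L_k$}
\dot w=A(\omega(s))w+f,\qquad w^i\text{ given at }s_0\text{ if its rate is }<k,\text{ at }s_1\text{ otherwise}.
\end{equation}
Call $\nu$ \emph{admissible} for $(L_k)$ if $k-1+\eta\le\nu\le k-\eta$. The first condition is dropped for $k=-1$, and the second for $k=2$.

\begin{lem}\label{lem:green}
For small $\ve$ the problem $(L_k)$ has a unique solution, holomorphic in $\omega$. For admissible $\nu$,
\[
\sup_se^{-\nu s}|w(s)|=\mathcal O\Big(\sup_se^{-\nu s}|f(s)|+\sum_{j=0,1}e^{-\nu s_j}|\text{datum at }s_j|\Big).
\]
The same holds in the norm $|\cdot|_x$ and in the $\ell^1$ norm.
\end{lem}
\begin{proof}
For $\ve=0$ integrate each component from the end where it is given. This costs a factor $\eta^{-1}$. Since $A_1$ is bounded in these norms, a Neumann series gives the general case.
\end{proof}

We need two kinds of regularity. The fine one is described by \emph{path functionals} on $I$. These are bounded holomorphic functions on the space of continuous paths $I\to P_\rho$. Evaluated on the orbit of $z$, a path functional becomes a function of $z$. Its derivative along $w$ is the derivative of the functional along the path $D\Phi_sw$. By Cauchy's estimate, this is bounded by the size of the functional times $\mathcal O(\|w\|_I)$. When a window of length $\ell$ is given, a quantity is called \emph{moderate} if it is bounded by $Ke^{C\eta\ell}$.

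The crude kind is \emph{tameness}. An array of functions, indexed by sites or frame indices, is \emph{$n$-tame at $x$} if it is holomorphic on $P_{e^{-Cn}}$, and its entries and their first derivatives are bounded there by $Ke^{Cn-\kappa D}$. Here $D$ is the diameter of the set formed by $x$, the indices and the site of differentiation. If $x$ is left out we just say $n$-tame. A map is tame if it extends holomorphically to such a set and its differential is tame. We use two facts constantly.
\begin{itemize}
\item[(T1)] Tameness is preserved by sums, products and contractions of indices. It is preserved by differentiation (Cauchy's estimate), and by composition with tame maps such as $\Phi_s$, $|s|\le Cn$ (Gronwall's lemma). Solutions of $(L_k)$ along orbit segments of length at most $Cn$, with tame data, are tame (differentiate the equation and use Lemma \ref{lem:green}). If a tame matrix has an inverse of norm at most $Ke^{Cn}$ on the real phase space, then this inverse is tame (Neumann series on a thinner neighborhood). The same holds for implicit functions with such a Jacobian matrix.
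\item[(T2)] If the entries of an $n$-tame array are bounded by $b\ge e^{-Cn}$, then their sum over all indices, with $x$ or one index fixed, is at most $Kn^Cb$. Indeed the terms with $D>C'n$ are negligible.
\end{itemize}

\section{Stable and unstable fields}\label{sec:su}
Fix an integer $\ell$ and take $f=0$ in the following problems, posed along the orbit of $z$.

Let $\bS^\ell_y(z)$ be the value at time $0$ of the solution of $(L_0)$ on $[0,\ell]$ with datum $S_y$ at $0$ and zero datum at $\ell$. We write $\bS_y^\ell=S_y+\sigma S_y$, which defines a matrix $\sigma$. Let $\bU^\ell_y(z)$ be the value at time $0$ of the solution of $(L_1)$ on $[-\ell,0]$ with zero datum at $-\ell$ and datum $U_y$ at $0$. Thus $\spn\bU^\ell$ is the image of $\spn U$ under $D\Phi_\ell$.

Let $\widehat Z_i(s)$ be the solution of $(L_1)$ on $[0,\ell]$ whose datum is $1$ in the component $i$ and $0$ in the others. For $i$ stable or central write $\widehat Z_i(0)=Z_i+RZ_i$. Define the \emph{defect} of a vector as
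\[
\sfd(w)=w^u-Rw^{cs},
\]
where $w^u$ is the unstable part of $w$ and $w^{cs}$ is the rest. By Lemma \ref{lem:green}, $\|\sigma\|+\|R\|=\mathcal O(\ve)$, $|\widehat Z_i(s)|_i=\mathcal O(e^{\eta s})$ and $|D\Phi_s\bS^\ell_y|_y=\mathcal O(e^{-(1-\eta)s})$ on $[0,\ell]$. In particular
\begin{equation}\label{eq:aligned}
\Big\|w-\sum_y\sfd_y(w)U_y\Big\|_{[0,\ell]}=\mathcal O(e^{\eta\ell})|w| .
\end{equation}

\begin{lem}\label{lem:lip}
Let $w$ have constant components, with $|w|\le1$. The derivatives along $w$ of $\widehat Z_i(0)$, $R$ and $\sigma$ are path functionals on $[0,\ell]$. They are moderate in the norms $|\cdot|_i$ and $\|\cdot\|$.
\end{lem}
\begin{proof}
The path $\zeta(s)=D\Phi_sw$ solves $(L_2)$, so it is a path functional with $|\zeta(s)|=\mathcal O(e^{(1+\eta)s})$. The derivative of $\widehat Z_i$ solves $(L_1)$ with zero data and source $\ve DA_1[\zeta]\widehat Z_i$. This source is $\mathcal O(e^{3\eta\ell}e^{(1-\eta)s})$. The derivative of $D\Phi_s\bS^\ell_y$ solves $(L_0)$ with a source that is $\mathcal O(e^{3\eta\ell}e^{-\eta s})$. Apply Lemma \ref{lem:green} and put $s=0$.
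\end{proof}

\begin{lem}\label{lem:div}
Let $I\ni0$ have length $\ell$. Suppose that $D\Phi_sY$, $s\in I$, is a path functional on $I$ with $|D\Phi_sY|_x\le b$. Then $\dv Y$ is a path functional on $I$, bounded by $b$ times a moderate factor.
\end{lem}
\begin{proof}
The flow preserves the volume, so we may assume $I=[0,\ell]$. Then $Y=\sum y^i\widehat Z_i(0)$, where the $y^i$ are the boundary data of $D\Phi_sY$. Hence
\[
\dv Y=\sum_i\big(\widehat Z_iy^i+y^i\dv\widehat Z_i\big).
\]
The first terms are controlled by Cauchy's estimate, since $\|\widehat Z_i\|_I=\mathcal O(e^{\eta\ell})$. Moreover $\dv\widehat Z_i=\sum_k(Z_k\widehat Z_i^k+\widehat Z_i^k\dv Z_k)$ is moderate by Lemma \ref{lem:lip}.
\end{proof}

\begin{lem}\label{lem:conv}
Let $D^{s,m}_y=\bS^{m+1}_y-\bS^m_y$ and $D^{u,m}_y=\bU^{m+1}_y-\bU^m_y$. Let $I=[0,m+1]$ in the first case and $I=[-m-1,0]$ in the second.
\begin{enumerate}
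\item[(a)] Let $D$ be either field. Then $D\Phi_sD$, $s\in I$, in the norm $|\cdot|_y$, and $\dv D$ are path functionals on $I$ bounded by $Ke^{-(1-C\eta)m}$.
\item[(b)] The limits $\bS_y$, $\bU_y$ span invariant bundles $E^s$, $E^u$, and
\[
|D\Phi_s\bS_y|_y+|D\Phi_{-s}\bU_y|_y\le Ke^{-s/2}\qquad(s\ge0).
\]
\item[(c)] The functions $\dv\bS^\ell_y$ and $\bS^\ell_y\sigma$, and their first derivatives along any $w$ with $|w|\le1$, are moderate.
\end{enumerate}
\end{lem}
\begin{proof}
On $[0,m]$ the path $D\Phi_sD^{s,m}_y$ solves $(L_0)$ with zero datum at $0$ and datum $\mathcal O(e^{-(1-\eta)m})$ at $m$. Lemma \ref{lem:green} with $\nu=-\eta$ and Lemma \ref{lem:div} give (a). The unstable case is symmetric.

The decay in (b) follows by passing to the limit. A solution that is $\mathcal O(e^{-(1-\eta)s})$ is determined by its stable components at time $0$, by Lemma \ref{lem:green} with $\nu=-1/2$ on long intervals. Hence $E^s$ is invariant, and so is $E^u$.

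For (c), sum (a) over $m<\ell$ and use $\|w\|_{[0,m+1]}=\mathcal O(e^{(1+\eta)m})$. This handles $\dv\bS^\ell_y$. Next, $w(\bS^\ell_y\sigma)=\bS^\ell_y(w\sigma)+[w,\bS^\ell_y]\sigma$, and both terms are moderate by Lemma \ref{lem:lip}.
\end{proof}

\section{Moves along unstable directions}\label{sec:moves}
Fix $\ell\ge n_0$ and a site $x$. Let $B=\{y\in\Lambda:|y-x|\le C_*\ell\}$, where $C_*$ is chosen in Lemma \ref{lem:avg}. The parameter $\tau\in\bR^B$ satisfies $\sum|\tau_y|\le\tau_0$. The constant $\tau_0$ depends only on the kernels chosen in Proposition \ref{prop:frame}, hence only on $W$ and $V$.

Let $v(s)=D\Phi_s\sum_y\tau_y\bU^\ell_y(z)$ for $s\in[-\ell,0]$. The vector $v(-\ell)$ has only unstable components. We call them $\hat v=\mathsf L\tau$. The \emph{move} is
\begin{equation}\label{eq:move}
g_\tau(z)=\Phi_\ell\big(\hat z\,n^-(\hat v)\big),\qquad\hat z=\Phi_{-\ell}z,
\end{equation}
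where $n^-(\hat v)$ multiplies each $\xi_y$ by $n^-(\hat v_y)$. Note that $\hat v$ is linear in $\tau$.

Let $\psi_z(u)$ be the point obtained from $z$ by multiplying each $\xi_y$ by the matrix $n^-(u^{U_y})a(u^{X_y})n^+(u^{S_y})$, and by moving the energy $\phi(h_y)\phi(h_{y+1})u^{E_y}$ from $y$ to $y+1$. If $\omega$ is the orbit of $z$, the orbit of $g_\tau z$ is $\omega^\tau=\psi_\omega(u)$, where
\begin{equation}\label{eq:rel}
\dot u=A(\omega)u+\ve\mathcal F(\omega,u),\qquad u(-\ell)=v(-\ell).
\end{equation}
The function $\mathcal F$ is holomorphic for $u$ near the set of real, purely unstable $u$ with $|u|\le\tau_0$, and it vanishes to second order at $u=0$. There is no nonlinear term for $\ve=0$, because $a(-s)n^\mp(t)a(s)=n^\mp(e^{\pm s}t)$. We use $(L_1)$ and \eqref{eq:rel} to define $v$, $u$ and $\omega^\tau$ for every path $\omega$, and for complex $\tau$.

We say that a path functional $Q(s)$, $s\in[-\ell,0]$, has \emph{exponent} $k$ if $Q(s)=\mathcal O(e^{ks})$ and, for each $\nu\in[0,1-4\eta]$,
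\[
DQ[\zeta](s)=\mathcal O(e^{(k-\nu)s})\qquad\text{whenever }|\zeta(s)|\le e^{-\nu s}.
\]
Analytic functions of $\omega(s)$ have exponent $0$, and exponents add under products. Suppose that the source in one of our linear problems has exponent $k$, that the data at $-\ell$ vanish and those at $0$ are constant, and that all of $[k-1+4\eta,k]$ is admissible. Then the solution has exponent $k$. Indeed its derivative solves the same problem, with zero data and the additional source $\ve DA_1[\zeta]Q$.

By this rule $v$ has exponent $1-\eta$. The difference $u-v$ solves $(L_2)$ with zero datum and source $\ve\mathcal F$. By contraction it exists, and $\ve^{-1}(u-v)$ has exponent $2-2\eta$. These estimates hold in the supremum norm and in the $\ell^1$ norm. The dependence of $u$ on $\omega$ carries a factor $\ve$.

We now define two classes of functions of $(z,\tau)$. We write $Q\in\cB$ if $Q$ is moderate, and so is its derivative along each $(w,\dot\tau)$ with $\|w\|_{[-\ell,0]}\le1$ and $|\dot\tau|\le1$. We write $Q\in\cR$ if moreover $wQ\in\cB$ for each $w$ with constant components and $|w|\le1$. For arrays these conditions are meant entrywise and uniformly. By (T2), both classes are closed under products of tame arrays, and under inversion when the inverse is moderate.

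If $Q$ has an exponent, then $Q(0)\in\cR$. Indeed $\zeta(s)=D\Phi_sw$ is a path functional with
\begin{equation}\label{eq:zeta}
|\zeta(s)|=\mathcal O(e^{5\eta\ell})e^{-(1-4\eta)s}.
\end{equation}
So $wQ(0)$ is a moderate path functional, and Cauchy's estimate applies to it. In particular $\bU^\ell_y\in\cR$.

\begin{lem}\label{lem:move}
The map $g_\tau$ is a diffeomorphism, and $g_\tau^{\pm1}$ are $\ell$-tame.
\begin{enumerate}
\item[(a)] $Dg_\tau$, $Dg_\tau^{-1}$ and $\partial_\tau g_\tau$ are in $\cB$. Also $\|Dg_\tau w\|_{[-\ell,0]}$ and $\|w\|_{[-\ell,0]}$ are comparable.
\item[(b)] The vectors $\partial_{\tau_y}g_\tau$ and $Dg_\tau^{-1}\partial_{\tau_y}g_\tau$ lie in $\spn\bU^\ell$. As matrices on $\ell^\infty$, both differ from $(U_y)_{y\in B}$ by $\mathcal O(\ve)$.
\item[(c)] The Jacobian $\sfJ_\tau$ of $g_\tau$ is $\ell$-tame at $x$, and $\sfJ_\tau^{\pm1}\in\cR$.
\end{enumerate}
\end{lem}
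\begin{proof}
The map $\hat z\mapsto\hat z\,n^-(\hat v)$ preserves each orbit of the group generated by the $U_y$. On such an orbit its differential is $1+\partial_U\hat v=\mathsf L(1+\mathsf K)\mathsf L^{-1}$, where $\mathsf Kw=\mathsf L^{-1}D\hat v[w\cdot\bU^\ell]$.

To estimate $\mathsf K$, note that $Dv[w\cdot\bU^\ell]$ solves $(L_1)$ with zero data and source $\ve DA_1[w\cdot\bU^\ell]v$. Subtract the solution $p$ of $(L_2)$ with zero datum and the same source. What remains is the homogeneous solution $\mathsf Kw\cdot\bU^\ell$. Hence $\mathsf Kw=-p^u(0)$. The source is $\ve$ times a functional of exponent $2-2\eta$. So $\mathsf K=\mathcal O(\ve)$, both in $\|\cdot\|$ and as a map $\ell^\infty\to\ell^1$, and it satisfies the derivative bounds of a functional with an exponent.

Thus $g_\tau$ is a local diffeomorphism of a compact manifold and preserves its boundary. It is homotopic to the identity, so it is a diffeomorphism. Tameness follows from (T1).

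The fields $U_y$ preserve the product measure $\prod dh\,d\xi$. Therefore
\[
\ln\sfJ_\tau=\operatorname{Tr}\ln(1+\mathsf K)+\int_0^1\sum_y\hat v_y\,(\dv U_y)\big(\hat z\,n^-(t\hat v)\big)\,dt .
\]
The trace of a matrix is bounded by its norm from $\ell^\infty$ to $\ell^1$, as one sees by testing on random signs. So $\ln\sfJ_\tau$ is bounded and obeys the same derivative bounds. This proves (c).

The map $Dg_\tau$ sends a variation $\zeta$ to $\partial_z\psi\,\zeta+\partial_u\psi\,Du[\zeta]$. The matrix $\partial_z\psi$ and its inverse are bounded, and $Du[\zeta]$ carries a factor $\ve$. So $\sup_se^{\nu s}|\zeta(s)|$ changes by a bounded factor, for each $\nu\in[0,1-4\eta]$. The case $\nu=0$ gives the second claim in (a). The case $\nu=1-4\eta$ and \eqref{eq:zeta} show that $Dg_\tau^{\pm1}$ are moderate. The first claim then follows from $u(0)\in\cR$.

Finally, (b) follows from \eqref{eq:move} and from $u(0)=\tau+\mathcal O(\ve)$.
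\end{proof}

The next lemma says that averaging over $\tau$ removes large derivatives, provided they come only from the defect.

\begin{lem}\label{lem:avg}
Let $c\in C_c^\infty(\bR^B)$, with $\int|c|$ and $\int|\partial_\tau c|$ moderate. Let $G(z,\tau)$ be moderate. For a direction $(w,\dot\tau)$ put $w'=Dg_\tau w+\partial_\tau g_\tau\dot\tau$, and let
\[
\mathsf E(w)=|w|+e^{C\ell}\sum_ye^{-\kappa|y-x|}|\sfd_y(w)| .
\]
Assume that $C_*$ is large in terms of the constants $C,\kappa$ in this formula.
\begin{enumerate}
\item[(a)] Suppose that $|dG(w,\dot\tau)|$ is at most a moderate multiple of $\|w\|_{[-\ell,0]}+|\dot\tau|+\mathsf E(w')$. Then $\int c\,G\,d\tau\in\cB$.
\item[(b)] Suppose that $|dG(w,\dot\tau)|$ is at most a moderate multiple of $|\dot\tau|+\mathsf E(w)$. Then $z'\mapsto\int c(\tau)G(g_\tau^{-1}z',\tau)d\tau$ has moderate first derivatives in all directions.
\end{enumerate}
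\end{lem}
\begin{proof}
(a) Fix $z$ and a $[-\ell,0]$-bounded $w$. For each $\tau$ choose $\dot\tau=\dot\tau(\tau)$ so that $\sfd_y(w')=0$ for $y\in B$. By Lemma \ref{lem:move}(b), this is a linear system with matrix $1+\mathcal O(\ve)$. By Lemmata \ref{lem:move}(a) and \ref{lem:lip}, $\dot\tau$ and $\partial_\tau\dot\tau$ are moderate. For $y\notin B$ the weight $e^{C\ell-\kappa|y-x|}$ is summable, with a bounded sum. So $dG(w,\dot\tau)$ is moderate. Now integrate by parts:
\[
w\int c\,G\,d\tau=\int c\;dG(w,\dot\tau)\,d\tau+\int G\sum_{y\in B}\partial_{\tau_y}(c\,\dot\tau_y)\,d\tau .
\]

(b) Fix $z'$ and $w'$, put $w=Dg_\tau^{-1}(w'-\partial_\tau g_\tau\dot\tau)$, and choose $\dot\tau$ so that $\sfd_y(w)=0$ for $y\in B$. When $\tau$ varies with $z'$ fixed, the point $z$ moves along $\spn\bU^\ell$ with bounded speed. Lemma \ref{lem:move}(a) therefore applies again, and we conclude as before.
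\end{proof}

\subsection*{Templates}
Let $\mathcal K$ be the space of $c_1\in C_c^\infty(\bR)$ with $\int c_1=\int tc_1=0$. Let $c_\ell(t)=\ell^2c_0(\ell^2t)$, where $c_0$ is a fixed smooth even probability density with compact support. We use the kernels
\[
c(\tau)=\prod_{y\in B}c_\ell(\tau_y)\qquad\text{and}\qquad c(\tau)=c_1(\tau_{y_0})\prod_{y\in B\setminus\{y_0\}}c_\ell(\tau_y),
\]
with $c_1\in\mathcal K$ and $y_0\in\{x,x+1\}$. Each of them annihilates the linear functions of $\tau$.

Let $\varpi^0$ be the solution of the variational equation along $\omega$ with $\varpi^0(0)=S_x$. It solves $(L_{-1})$ and has exponent $-1-\eta$. Let $\varpi^\tau$ be the solution along $\omega^\tau$ that has the same stable components as $\varpi^0$ at time $-\ell$, and satisfies $\varpi^\tau(0)\in\spn\bS^\ell(g_\tau z)$.

The difference $\varpi^\tau-\varpi^0$ solves $(L_0)$ along $\omega^\tau$, with source $\ve(A_1(\omega^\tau)-A_1(\omega))\varpi^0$. Its datum at $-\ell$ is zero. Its datum at $0$ is $\sigma$ applied to the stable part of $\varpi^\tau(0)$, with $\sigma=\sigma(g_\tau z)$. For the moment we treat $\sigma$ as an independent matrix in a small complex ball. By contraction $\varpi^\tau-\varpi^0$ exists, is holomorphic in $\sigma$, and has exponent $-2\eta$ in the norm $|\cdot|_x$. Its size carries a factor $\ve+\|\sigma\|$.

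Put
\[
f^\tau=\ve\big(A_1(\omega^\tau)-A_1(\omega)\big)\varpi^\tau-\ve DA_1(\omega)[v]\,\varpi^0 .
\]
Since $\omega^\tau=\psi_\omega(u)$, Taylor's formula shows that $A_1(\omega^\tau)-A_1(\omega)-DA_1[v]$ has exponent $2-2\eta$. Hence $\ve^{-1}f^\tau$ has exponent $1-3\eta$. Let $p^\tau$ solve $(L_1)$ along $\omega$, with zero data and source $f^\tau$. Then $\ve^{-1}p^\tau$ also has exponent $1-3\eta$. Define the pulled back stable vector and the \emph{template} by
\[
\Xi_\tau=Dg_\tau^{-1}\varpi^\tau(0),\qquad\bT[x,c]=\int c(\tau)\big(\varpi^\tau(0)-p^\tau(0)\big)\,d\tau .
\]

\begin{lem}\label{lem:temp}
The field $\bT[x,c]$ is $\ell$-tame at $x$, and the following hold.
\begin{enumerate}
\item[(a)] $\int c\,\Xi_\tau\,d\tau-\bT[x,c]\in\spn\bU^\ell$, and $\Xi_\tau\in\cB$.
\item[(b)] $\bT[x,c]\in\cR$.
\item[(c)] $|\bT[x,c]-(\int c)S_x|_x=\mathcal O(\ve)$. For a kernel of the second kind, as $\ve\to0$ and $\ell\to\infty$, the central part of $\ve^{-1}\bT[x,c]$ converges to that of
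\begin{equation}\label{eq:I}
\mathcal I=-\int_\bR e^{-s}\int_\bR c_1(t)\,[S_x,\cY_0+\vartheta\cY_1]\big(z\,n^-_{y_0}(t)\,a(s)\big)\,dt\,ds .
\end{equation}
Here $n^-_{y_0}$ acts on the site $y_0$ and $a(s)$ acts on all sites. The convergence is in $|\cdot|_x$, uniformly in $z$, $x$ and $N$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The last term of $f^\tau$ is linear in $\tau$. Hence $\int c\,(\varpi^\tau-p^\tau)d\tau$ solves the homogeneous equation along $\omega$. At time $-\ell$ its stable and central components are those of $\int c\,\varpi^\tau d\tau$.

On the other hand $\operatorname{Ad}(n^-(t))S=S-2tX-t^2U$ and $\operatorname{Ad}(n^-(t))X=X+tU$. By \eqref{eq:move}, modulo unstable components,
\[
D\Phi_{-\ell}\,\Xi_\tau=\varpi^\tau(-\ell)-2\sum_y\hat v_y\,(\varpi^0)^{S_y}(-\ell)\,X_y .
\]
The last sum is linear in $\tau$, so it integrates to zero. The two vectors in (a) thus have the same stable and central components at time $-\ell$, which proves the first claim. The second follows from Lemmata \ref{lem:move} and \ref{lem:lip}.

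(b) The integrand is $\mathcal G(\omega,\tau,\sigma(g_\tau z))$, where $\mathcal G$ is holomorphic and is in $\cR$ for fixed $\sigma$. The first derivatives of $\sigma$ are moderate, so $\bT\in\cB$. Let $w_0$ be constant. The derivative of the integrand along $w_0$ is an element of $\cB$ plus
\[
G=\sum_i(Dg_\tau w_0)^i\,\partial_\sigma\mathcal G\big[(Z_i\sigma)(g_\tau z)\big].
\]
Differentiate $G$ along $(w,\dot\tau)$. All terms are moderate, except possibly the one containing $w'(Z_i\sigma)$. Split $w'$ as in \eqref{eq:aligned}. The part with zero defect gives a moderate term, by Lemma \ref{lem:lip} and Cauchy's estimate.

It remains to consider $\sfd_y(w')\,U_yZ_i\sigma$. The matrix $\sigma$ is $\ell$-tame, and $\partial_\sigma\mathcal G[\sigma']$ depends on $\sigma'$ only through its action on $\varpi^\tau(0)$, which is bounded in $|\cdot|_x$. So this term is at most $Ke^{C\ell-\kappa|y-x|}|\sfd_y(w')|$, with $C,\kappa$ independent of $C_*$. Lemma \ref{lem:avg}(a) gives $w_0\bT\in\cB$.

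(c) The first claim is contained in the estimates above. Next, by the equation defining $\bS^\ell$, the central part of $\varpi^\tau(0)$ is that of
\[
-\ve\int_0^\ell e^{-s}[S_x,\cY](\Phi_sg_\tau z)\,ds+\mathcal O(\ve^2).
\]
The central part of $p^\tau(0)$ is that of $\int_{-\ell}^0f^\tau ds+\mathcal O(\ve^2)$. After division by $\ve$, both integrands are $\mathcal O(e^{-|s|/2})$. On bounded time intervals, as $\ve\to0$, $\Phi_sg_\tau z$ tends to $zn^-(\tau)a(s)$ and $\varpi^\tau(s)$ tends to $e^{-s}S_x$. Terms that are affine in $\tau$ are killed by $c$, and the $\tau_y$ with $y\neq y_0$ tend to zero. This gives \eqref{eq:I}.
\end{proof}

\begin{prop}\label{prop:frame}
Let $\vartheta$, then $\ve$, be small, and let $n_0$ be large. For each stable or central index $j$, with site $x$, there is a field $\bT_j=\sum\chi\,\bT[x,c]$ with the following properties. The sum has a bounded number of terms. The $\chi$ are analytic functions of the sites $x,x+1$, independent of $\ell$. The matrix with columns $\bT_j$ and $\bU^\ell_y$ has an $\ell$-tame inverse $\mathsf G\in\cR$, with $\|\mathsf G\|\le K$.
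\end{prop}
\begin{proof}
For $j=S_x$ take the template with the kernel of the first kind. It equals $S_x+\mathcal O(\ve)$.

For $j=X_x$ take $y_0=x$ and consider the $X_x$ component of \eqref{eq:I} at $\vartheta=0$. By \eqref{eq:first} and Lemma \ref{lem:nd}, at each point it is nonzero for some $c_1$. It is continuous in $(h_x,\xi_x)$. By compactness there are finitely many kernels $c_1$, and coefficients $\chi_1$, for which the corresponding combination lies in $[\frac12,\frac32]$ everywhere. By approximation the $\chi_1$ can be taken analytic. Put $\chi=\chi_1/\ve$.

For $j=E_x$ take $y_0=x+1$. Terms of $[S_x,\cY]$ that do not depend on $\xi_{x+1}$ contribute nothing to \eqref{eq:I}. So $\mathcal I$ is proportional to $\vartheta$ and, by \eqref{eq:first}, its only bond component is along $E_x$. We normalize that component in the same way, using Lemma \ref{lem:nd}, and put $\chi=\chi_1/(\vartheta\ve)$.

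Order the central indices as $(X,E)$. By Lemma \ref{lem:temp}(c), the central block of the central columns converges to
\[
\begin{pmatrix}D_1+\vartheta B_1&B_2\\ \vartheta B_3&D_2\end{pmatrix}.
\]
The $D_k$ are diagonal with entries in $[\frac12,\frac32]$. The $B_k$ are banded, and bounded independently of $\vartheta$ and $N$. For small $\vartheta$ this matrix has a bounded inverse in $\|\cdot\|$. The central columns are $\mathcal O(1)$, and the others are $S_x+\mathcal O(\ve)$ and $U_y+\mathcal O(\ve)$. So the full matrix is invertible too. The remaining claims follow from Lemma \ref{lem:temp}(b) and (T1).
\end{proof}

\section{The decomposition}\label{sec:dec}
An \emph{atom of order $n$ at $x$} is a vector field $Y$ with the following properties.
\begin{itemize}
\item Its components, and the variables on which they depend, are within distance $n$ of $x$.
\item The components are holomorphic and bounded by $e^n$ on $P_{e^{-n}}$.
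\item On $P$,
\begin{equation}\label{eq:atom}
|Y|\le1,\qquad|\dv Y|\le1,\qquad|wY^i|\le\|w\|_{[0,n]} .
\end{equation}
\end{itemize}

\begin{lem}\label{lem:trunc}
There is $\alpha\in(0,\frac12)$, independent of $\eta$ and $\ve$, with the following property. Let $m\ge n_0$ and let $Y$ be $m$-tame at $x$. Suppose that $e^{m/2}Y$ satisfies \eqref{eq:atom} with $n=m+1$. Then $Y=\sum_{n>m}e^{-2\alpha n}Y_n$, where $Y_n$ is an atom of order $n$.

Moreover, the field $Y_x$ of Lemma \ref{lem:coord}, and each field $G(h_x,h_{x+1})E_x$ with $G$ smooth, have the form
\begin{equation}\label{eq:sum}
K\sum_{n\ge n_0}e^{-2\alpha n}Y_n .
\end{equation}
\end{lem}
\begin{proof}
Obtain $Y^{[r]}$ from $Y$ by dropping the components at distance more than $r$ from $x$, and freezing the variables at those sites. The field $Y-Y^{[r]}$, its first derivatives and its divergence are bounded by $Ke^{Cm-\kappa r}$. Take $r_0=C'm$ with $C'$ large. Then $Y^{[r_0]}$ is $2e^{-m/2}$ times an atom of order $r_0$. For $r\ge r_0$, the field $Y^{[r+1]}-Y^{[r]}$ is $e^{-\kappa r/2}$ times an atom of order $r+1$. This proves the first claim, and the same truncation applies to $Y_x$.

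For $GE_x$, extend $G$ with compact support and let $G_n$ be its convolution with a Gaussian of width $e^{-n}$. Then $G_n$ is bounded on the strip of width $e^{-n}$, and $G_{n+1}-G_n$ is $\mathcal O(e^{-n})$ in $C^1$.
\end{proof}

The main step is the following.

\begin{prop}\label{prop:step}
Let $Y$ be an atom of order $n\ge n_0$ at $x$, and let $\ell\ge n$. There are arrays $\sfa_y,\sfb_y$, $\ell$-tame at $x$, such that
\begin{equation}\label{eq:step}
\dv Y=\dv\sum_y\sfa_y\bS^\ell_y+\dv\sum_y\sfb_y\bU^\ell_y .
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] $e^{-Cn}\sfb_y\in\cB$;
\item[(b)] $\sfa_y$ and all its first derivatives are moderate.
\end{enumerate}
\end{prop}
\begin{proof}
Expand $Y$ in the frame of Proposition \ref{prop:frame}. The coefficients are $\mathsf GY$. They are bounded by $K$ and $\ell$-tame at $x$. By Cauchy's estimate $e^{-Cn}Y\in\cR$, so the coefficients are in $e^{Cn}\cR$. The terms along $\bU^\ell$ go into $\sfb$.

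Each remaining term has the form $\gamma\,\bT[x',c]$, with $\gamma=\chi\sum_i\mathsf G_{ji}Y^i$ and $x'$ the site of $j$. By Lemma \ref{lem:temp}(a) we can replace it by $\int c\,\gamma\,\Xi_\tau d\tau$. This changes $\sfb$ by an element of $e^{Cn}\cB$. All arrays below are tame, so by (T2) it suffices to estimate each term separately.

\emph{The identity.} For fixed $\tau$ define a vector field $A_\tau$ by
\[
A_\tau(g_\tau z)=\sfJ_\tau^{-1}\gamma\,\varpi^\tau(0).
\]
It lies in $\spn\bS^\ell$, and it is the push-forward of the vector density $\gamma\Xi_\tau$. Therefore
\[
f_\tau:=\dv(\gamma\Xi_\tau)=\sfJ_\tau\cdot(\dv A_\tau)\circ g_\tau .
\]
Transport the density $f_\tau$ along the isotopy $g_{t\tau}$, $t\in[0,1]$. At $t=1$ it becomes $\dv A_\tau$. The continuity equation gives
\begin{equation}\label{eq:cont}
\dv(\gamma\Xi_\tau)=\dv A_\tau+\dv\int_0^1\big(\sfJ_{t\tau}^{-1}f_\tau\,\partial_tg_{t\tau}\big)\circ g_{t\tau}^{-1}\,dt .
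\end{equation}
By Lemma \ref{lem:move}(b), the last field lies in $\spn\bU^\ell$. Integrating against $c$ and summing, we obtain \eqref{eq:step}.

\emph{Proof of (a).} By Lemma \ref{lem:move} it is enough to show that $f_\tau\in e^{Cn}\cB$. Write $A_\tau=\sum_y\sfa_{\tau,y}\bS^\ell_y$. Then
\[
\dv A_\tau=\sum_y\big(\bS^\ell_y\sfa_{\tau,y}+\sfa_{\tau,y}\dv\bS^\ell_y\big).
\]
The function $\sfa_{\tau,y}\circ g_\tau$ is a holomorphic function of $\sigma(g_\tau z)$, and for fixed $\sigma$ it is in $e^{Cn}\cR$. Its derivative at fixed $\sigma$ along $Dg_\tau^{-1}\bS^\ell_y$ is thus in $e^{Cn}\cB$. The other terms involve only $\sigma$, $\bS^\ell_y\sigma$ and $\dv\bS^\ell_y$, evaluated at $g_\tau z$. These have moderate first derivatives by Lemmata \ref{lem:lip} and \ref{lem:conv}(c). This proves (a).

\emph{Proof of (b).} The function $\sfa_y$ is a sum of terms $\int c\,G(g_\tau^{-1}z',\tau)\,d\tau$, with
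\[
G=\chi\,\sfJ_\tau^{-1}\,(\varpi^\tau)^{S_y}(0)\;\mathsf G_{ji}\,Y^i .
\]
All the factors are moderate, and all but $Y^i$ have moderate first derivatives. By \eqref{eq:aligned}, \eqref{eq:atom} and Cauchy's estimate,
\[
|wY^i|\le Ke^{\eta\ell}|w|+Ke^{Cn}\sum_{|y'-x|\le n}|\sfd_{y'}(w)| .
\]
Here $|i-x|\le n\le\ell$ and $|\mathsf G_{ji}|\le Ke^{-\kappa|i-j|}$. So $G$ satisfies the hypothesis of Lemma \ref{lem:avg}(b), for the moves centered at $x'$, with constants $C,\kappa$ independent of $C_*$. That lemma proves (b).
\end{proof}

We can now state the decomposition. A function $f$ with $|f|\le1$ is \emph{$s$-good at $x$, with scale $L\ge1$}, if there are smooth vector fields $A_k$ such that:
\begin{itemize}
\item $A_k$ converges uniformly to a section $A$ of $E^s$ with $|A|_x\le e^L$;
\item $\dv A_k$ converges uniformly to $f$;
\item $|\bS_y\dv A_k|\le e^{L-\kappa|y-x|}$ for all $k$ and $y$.
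\end{itemize}
We define \emph{$u$-good} in the same way, with $E^u$ and $\bU_y$. Both classes are closed under countable convex combinations.

\begin{thmm}\label{thm:dec}
Let $Y$ have the form \eqref{eq:sum}, with atoms at $x$. Then
\[
\dv Y=K\sum_{L\ge1}e^{-\alpha'L}\big(f^s_L+f^u_L\big),
\]
where $f^s_L$ is $s$-good and $f^u_L$ is $u$-good at $x$ with scale $L$. The constants $K$ and $\alpha'>0$ do not depend on $x$ or $N$.
\end{thmm}
\begin{proof}
Consider first an atom $Y$ of order $n$. Apply Proposition \ref{prop:step} with $\ell=M_0n$, where $M_0\ge2$ is a large integer. Put $A^s=\sum\sfa_y\bS_y$ and $A^u=\sum\sfb_y\bU_y$. Then
\begin{equation}\label{eq:err}
\dv Y=\dv A^s+\dv A^u-\sum_{m\ge\ell}\big(\dv Y^{s,m}+\dv Y^{u,m}\big),
\end{equation}
where $Y^{s,m}=\sum_y\sfa_yD^{s,m}_y$ and $Y^{u,m}=\sum_y\sfb_yD^{u,m}_y$. The divergences of $A^s$ and $A^u$ are defined by this series.

\emph{The errors.} The field $Y^{s,m}$ is $m$-tame at $x$. We have
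\[
\dv Y^{s,m}=\sum_y\big(D^{s,m}_y\sfa_y+\sfa_y\dv D^{s,m}_y\big).
\]
By Lemma \ref{lem:conv}(a) and Proposition \ref{prop:step}(b), the three quantities in \eqref{eq:atom}, for the window $[0,m+1]$, are at most $Ke^{-(1-C\eta)m}$.

We pull $Y^{u,m}$ back by $\Phi_{m+1}$ and obtain a field $\widetilde Y^{u,m}$ with
\[
\dv Y^{u,m}=(\dv\widetilde Y^{u,m})\circ\Phi_{-m-1}.
\]
The image under $D\Phi_{m+1}$ of a $[0,m+1]$-bounded vector is $[-m-1,0]$-bounded. Also $\|D^{u,m}_y\|_{[-m-1,0]}\le Ke^{-(1-C\eta)m}$. So we only differentiate $\sfb_y$ in directions controlled by Proposition \ref{prop:step}(a). Hence the three quantities for $\widetilde Y^{u,m}$ are at most $Ke^{Cn-(1-C\eta)m}$. This field is also $m$-tame at $x$.

Fix $M_0$ so that $Cn\le\ell/4$. For small $\eta$ and large $n_0$, all these bounds are below $e^{-m/2}$. By Lemma \ref{lem:trunc}, the sum in \eqref{eq:err} is a sum of terms
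\begin{equation}\label{eq:child}
e^{-2\alpha n'}(\dv Y')\circ\Phi_{-s},\qquad n'>\ell,\quad0\le s\le n',
\end{equation}
where $Y'$ is an atom of order $n'$ at $x$. There are at most $2n'$ terms of order $n'$.

\emph{The main terms.} By Proposition \ref{prop:step}(b) and Lemma \ref{lem:conv}(c), $\dv\sum\sfa_y\bS^\ell_y$ is moderate. Since $|\dv Y|\le1$, \eqref{eq:step} shows that $\dv\sum\sfb_y\bU_y^\ell$ is moderate too. We choose $\eta$ so that $C\eta M_0\le\alpha/2$. Then
\[
|\dv A^s|+|\dv A^u|\le Ke^{\alpha n/2}.
\]

Take $A_k=\sum\sfa_y\bS^k_y$ for $k\ge\ell$. The vector $\bS_y$ has bounded forward orbit. By Lemma \ref{lem:conv}(a) and the $\ell$-tameness of $\sfa$, we have $|\bS_y\dv Y^{s,m}|\le Ke^{C\ell-m/2}$. By $m$-tameness the same quantity is at most $Ke^{Cm-\kappa|y-x|}$. A weighted geometric mean of the two bounds is summable in $m$, and gives
\[
|\bS_y\dv A_k|\le Ke^{C\ell-\kappa|y-x|}.
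\]
So $\dv A^s$ is $Ke^{\alpha n/2}$ times an $s$-good function of scale $Cn$. In the same way $\dv A^u$ is such a multiple of a $u$-good function. Since $E^s$ and $E^u$ are invariant, composition with $\Phi_{-s}$, $0\le s\le2n$, only increases the constant $C$ in the scale.

\emph{Iteration.} Give a term $b\,(\dv Y)\circ\Phi_{-s}$, with $Y$ an atom of order $n$, the weight $|b|e^{\alpha n}$. The terms \eqref{eq:child} have total weight at most $\sum_{n'>n_0}2n'e^{-\alpha n'}\le\frac12$. We apply the same step to each of them, and so on. The total weight is at least halved at each generation. The orders at least double, so the accumulated shift of an atom of order $n$ is at most $2n$. The sum \eqref{eq:sum} has weight at most $K$, and the remainder tends to zero uniformly by \eqref{eq:atom}.

We obtain $\dv Y$ as a sum of good functions. An atom of order $n$ contributes functions of scale $Cn$, with coefficient at most $Ke^{-\alpha n/2}$ times its weight. Grouping the terms by scale proves the theorem.
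\end{proof}

\section{Upper and lower bounds}\label{sec:var}
In this section $\bE=\bE_\beta$ and $\langle f,g\rangle=\bE(fg)$.

\begin{lem}\label{lem:conc}
For each $x$ let $f_x$ be good at $x$ with scale $L$, all of the same type. Then, for all $\lambda$ and $t\ge0$,
\[
\bE\exp\Big(\int_0^t\sum_x\lambda_xf_x\circ\Phi_s\,ds\Big)\le e^{KL^2t\|\lambda\|_2^2},\qquad\bE\Big(\sum_x\lambda_xf_x\Big)^2\le KL\|\lambda\|_2^2 .
\]
\end{lem}
\begin{proof}
We treat the unstable case. The other is obtained by reversing time. Let $A_x$ be the field associated with $f_x$. We integrate by parts with the smooth approximations of the $f_y$ and then pass to the limit. By Lemma \ref{lem:conv}(b),
\[
|A_x(f_y\circ\Phi_{-s})|\le Ke^{2L-s/2-\kappa|x-y|}\qquad(s\ge0).
\]
Taking $s=0$ and using also $|f_x|\le1$, we get the second claim.

Choose $L'=CL$ so that the right hand side is at most $Ke^{-s/4-\kappa|x-y|/2}$ whenever $s>L'$ or $|x-y|>L'$. The sites with $|\lambda_x|>L'^{-2}$ contribute at most $tL'^2\|\lambda\|_2^2$ to the exponent. So we may assume $|\lambda_x|\le L'^{-2}$ for all $x$.

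Let $Q=\int_0^t\sum_y\lambda_yf_y\circ\Phi_{-s}\,ds$. By stationarity, the expectation to be estimated is $\mathcal Z(t)=\bE e^Q$, and $\mathcal Z'(t)=\sum_x\lambda_x\bE(f_xe^Q)$. Write $Q=Q'+Q''$, where $Q'$ collects the terms with $s\le L'$ and $|y-x|\le L'$. Then
\[
|Q'|\le L'\sum_{|y-x|\le L'}|\lambda_y|\le3,\qquad\bE(f_xe^{Q''})=-\bE(e^{Q''}A_xQ'').
\]
Therefore
\[
|\bE(f_xe^Q)|\le K\mathcal Z(t)\Big(L'\sum_{|y-x|\le L'}|\lambda_y|+\sum_ye^{-\kappa|x-y|/2}|\lambda_y|\Big).
\]
This gives $\mathcal Z'\le KL^2\|\lambda\|_2^2\,\mathcal Z$.
\end{proof}

Suppose $\bE e^{sQ_k}\le e^{s^2b_k^2}$ for all real $s$. By H\"older's inequality, $\sum Q_k$ satisfies the same bound with $b=\sum b_k$. Theorem \ref{thm:dec} and Lemma \ref{lem:conc} thus give the following.

\begin{cor}\label{cor:conc}
For each $x$ let $Y_x$ have the form \eqref{eq:sum}, with atoms at $x$ and a common constant. Then, for all $\lambda$ and $t\ge0$,
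\[
\bE\exp\Big(\int_0^t\sum_x\lambda_x(\dv Y_x)\circ\Phi_s\,ds\Big)\le e^{Kt\|\lambda\|_2^2}.
\]
\end{cor}

This proves Theorem \ref{thm:eq}(a). For the lower bounds we need a discrete gradient that is a divergence.

\begin{lem}\label{lem:grad}
Let the chain be balanced and $F\in C^\infty_c((1,2))$. There is a smooth $G$ such that
\[
F(h_{x+1})-F(h_x)=\dv\big(G(h_x,h_{x+1})E_x\big).
\]
\end{lem}
\begin{proof}
With $b=h+h'$, put
\[
\widetilde G(h,h')=\int_{\max\{1,b-2\}}^hu(b-u)\big(F(u)-F(b-u)\big)\,du .
\]
Then $(\partial_{h'}-\partial_h)\widetilde G=hh'(F(h')-F(h))$. The function $\widetilde G$ is smooth, since for $b$ near $3$ the integrand vanishes near the lower limit. The integrand is odd about $b/2$, so $\widetilde G$ vanishes on the whole boundary of $[1,2]^2$. It also vanishes near the corners. Hence $G=\widetilde G/(hh'\phi(h)\phi(h'))$ is smooth. The Liouville density is $\prod h_x$, and the claim follows.
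\end{proof}

\begin{lem}\label{lem:lower}
Theorem \ref{thm:eq}(b) holds.
\end{lem}
\begin{proof}
Choose $F$ with $\chi_F:=\operatorname{Cov}(F(h_x),h_x)>0$. Write $\Psi=\Psi_\lambda$ and $b=\|\nabla\lambda\|_2$. Let
\[
G=\sum_x\nabla\lambda_x\big(F(h_{x+1})-F(h_x)\big)=-\sum_x\Delta\lambda_x\,F(h_x).
\]
Since the $h_x$ are independent, $\langle G,\Psi(0)\rangle=\chi_Fb^2$ and $\bE G^2\le K\|\Delta\lambda\|_2^2$. By Lemma \ref{lem:grad} and Theorem \ref{thm:dec}, $G=G^s+G^u$, where the two terms collect the $s$-good and the $u$-good functions.

We claim that
\begin{equation}\label{eq:oneside}
\int_0^\infty\big(|\langle G^s,\Psi(s)\rangle|+|\langle G^u,\Psi(-s)\rangle|\big)\,ds\le Kb^2 .
\end{equation}
Let $f=\sum\nabla\lambda_xf_x$, with $f_x$ $s$-good of scale $L$. For every vector $w$ we have $|w\Psi(0)|\le\sum_y|\nabla\lambda_y||w^{E_y}|$. Integrating by parts,
\[
|\langle f,\Psi(s)\rangle|\le Ke^{L-s/2}b^2 .
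\]
For $s\le2L$ we compare with the time $2L$. By Lemma \ref{lem:conc} and Theorem \ref{thm:eq}(a),
\[
|\langle f,\Psi(s)-\Psi(2L)\rangle|\le KLb^2 .
\]
So $f$ contributes at most $KL^2b^2$ to the integral. The unstable case is symmetric, and summing over $L$ proves \eqref{eq:oneside}.

Let $Q=\int_0^t(G^u-G^s)\circ\Phi_s\,ds$. By Lemma \ref{lem:conc}, $\bE Q^2\le Ktb^2$. By stationarity,
\[
\langle Q,\Psi(t)-\Psi(0)\rangle=\int_0^t\langle G^u-G^s,\Psi(s)-\Psi(-s)\rangle\,ds .
\]
By \eqref{eq:oneside}, this differs from $\int_0^t\langle G,\Psi(s)+\Psi(-s)\rangle ds$ by at most $Kb^2$. Moreover
\[
\langle G,\Psi(s)+\Psi(-s)\rangle=2\chi_Fb^2-\langle G\circ\Phi_s-G,\Psi(s)-\Psi(0)\rangle,
\]
and the last term is at most $K\sqrt s\,b\,\|\Delta\lambda\|_2$ in absolute value. The Cauchy--Schwarz inequality now gives
\[
2\chi_Ftb^2-Kb^2-Kt^{3/2}b\|\Delta\lambda\|_2\le K\sqrt t\,b\,\big(\bE(\Psi(t)-\Psi(0))^2\big)^{1/2}.
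\]
For $t_0\le t\le c_*b^2/\|\Delta\lambda\|_2^2$, with $t_0$ large and $c_*$ small, the left hand side is at least $\chi_Ftb^2$.
\end{proof}

\appendix
\section{The templates do not vanish}
We use four classical facts.

First, every horocycle is dense in $T^1M$ \cite{He}.

Second, let $v_k$, $k\ge1$, be an orthonormal basis of non constant real Laplace eigenfunctions on $M$. The $v_k$ generate mutually orthogonal irreducible subrepresentations of $L^2(T^1M)$, see \cite[Chapter 2]{Bu}.

Third, each of these has a Kirillov model, see \cite{Bu,JL}. It is unitarily equivalent to $L^2(\bR,dy/|y|)$, where $n^-(t)$ acts as multiplication by $e^{ity}$ and $a(s)$ acts by $f(y)\mapsto f(e^{-s}y)$. For $y>0$, $v_k$ corresponds to a nonzero multiple of $\mathsf w(y)=y^{1/2}K_\nu(y)$, where $\frac14-\nu^2>0$ is the eigenvalue. For $\operatorname{Re}\zeta>0$ its Mellin transform is
\[
\mathcal M(\zeta)=\int_0^\infty y^{\zeta-1}\mathsf w(y)\,dy=2^{\zeta-\frac32}\,\Gamma\Big(\frac{\zeta+\frac12+\nu}2\Big)\Gamma\Big(\frac{\zeta+\frac12-\nu}2\Big)\neq0 .
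\]

Fourth, Wiener's theorem: if $\psi\in L^\infty(\bR)$, $\mathsf k\in L^1(\bR)$, $\psi*\mathsf k=0$ and $\hat{\mathsf k}$ has no zeros, then $\psi=0$.

\begin{lem}\label{lem:nd}
Assume {\rm(ND)}. Let $g(s,\xi')$ be either $(SW)(\xi')$ or $(S_1X_2V)(\xi a(s),\xi')$, where $\xi\in T^1M$ is arbitrary and the subscripts refer to the two arguments of $V$. For each $\xi'\in T^1M$ there is $c_1\in\mathcal K$ with
\[
\mathcal I(c_1,\xi')=\int_\bR e^{-s}\int_\bR c_1(t)\,g\big(s,\xi'n^-(t)a(s)\big)\,dt\,ds\ne0 .
\]
The integral is continuous in $(\xi,\xi')$.
\end{lem}
\begin{proof}
Since $n^-(t)a(s)=a(s)n^-(e^st)$, the inner integral is $\mathcal O(e^{2s})$ as $s\to-\infty$. This gives convergence and continuity.

Suppose that $\mathcal I(c_1,\xi')=0$ for some $\xi'$ and all $c_1\in\mathcal K$. The space $\mathcal K$ is translation invariant, so the same holds along the horocycle of $\xi'$, and hence everywhere.

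In both cases $g(s,\cdot)=\sum_k\psi_k(s)Zv_k$, with bounded continuous $\psi_k$. In the first case $Z=U$ and $\psi_k=\int Wv_k$. In the second $Z=X$ and
\[
\psi_k(s)=\int_M(S_1V)(\xi a(s),q')\,v_k(q')\,dq' .
\]
Project on the representation generated by $v_k$. There $U=iy$ and $X=-y\partial_y$. For each $y>0$ some $c_1\in\mathcal K$ has $\int c_1(t)e^{ity}dt\neq0$. So
\[
\int_\bR e^{-s}\psi_k(s)\,(Z\mathsf w)(e^{-s}y)\,ds=0\qquad\text{for all }y>0 .
\]
This says that $\psi_k*\mathsf k=0$, where $\mathsf k(u)=e^u(Z\mathsf w)(e^u)$ is integrable. The integral $\int\mathsf k(u)e^{i\upsilon u}du$ equals $i\mathcal M(2+i\upsilon)$ for $Z=U$, and $(1+i\upsilon)\mathcal M(1+i\upsilon)$ for $Z=X$. Neither vanishes, so $\psi_k=0$ for all $k$.

In the first case $W$ is then constant. In the second, $d_qV(q,q')w$ does not depend on $q'$, where $q$ is the base point of $\xi$ and $w$ is the unit normal to $\xi$. Both conclusions contradict (ND).
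\end{proof}

\end{document}
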